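\documentclass{elsarticle}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[paperheight=11in,paperwidth=8.5in,margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator\dist{dist}

\begin{document}

\begin{frontmatter}
\title{Improved diameter bounds for the shortest closed geodesic on 2-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We prove that every Riemannian 2-sphere of diameter $D$ carries a closed geodesic of length at most $3D$. When the curvature is non-negative we lower this bound to $\sqrt5\,D$, and we lower it further when the curvature is pinched. The previous bounds were $4D$ in general and $3D$ in non-negative curvature.
\end{abstract}
\begin{keyword} closed geodesics; diameter; theta-graphs; spheres
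\MSC[2020] 53C22 \sep 53C23
\end{keyword}
\end{frontmatter}

\section{Introduction}

Write $L(M)$ for the length of a shortest non-constant closed geodesic on a closed Riemannian manifold $M$, and $D(M)$ for the diameter. A question of Gromov \cite{Gro83} is whether the ratio $L/D$ can be bounded in terms of the dimension alone. For the 2-sphere the answer is yes. Croke \cite{croke} obtained the constant $9$, Maeda \cite{maeda} the constant $5$, and Nabutovsky and Rotman \cite{NR} and Sabourau \cite{Sab} the constant $4$. Rotman \cite{rot} showed that in this last bound the diameter may be replaced by the radius $R=\min_x\max_y\dist(x,y)$, and Chen \cite{chen} extended the bound $4D$ to orbifolds. In the other direction, Balacheff, Croke, and Katz \cite{bck} found Zoll metrics near the round one with $L>2D$.

Adelstein and Vargas Pallete \cite{AVP} proved that $L\leq 3R\leq 3D$ on 2-spheres of non-negative curvature. As far as we know, $4$ in general and $3$ in non-negative curvature have remained the best constants. We improve both. All metrics in this paper are smooth.

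\begin{theorem}\label{main} Every Riemannian 2-sphere satisfies $L(S^2,g)\leq 3D(S^2,g)$.
\end{theorem}

\begin{theorem}\label{nonneg} Every non-negatively curved 2-sphere satisfies $L(S^2,g)\leq \sqrt5\,D(S^2,g)$.
\end{theorem}

The examples of \cite{bck} have positive curvature, so the optimal constant in Theorem~\ref{nonneg} is greater than $2$ and at most $\sqrt5\approx 2.236$. We do not claim that either theorem is sharp.

A metric of positive curvature is \emph{$\delta$-pinched} if $K_{\min}/K_{\max}\geq\delta$. For such metrics the bound $L\leq 2D/\sqrt\delta$ was proved in \cite{AVP} when $\delta>(4+\sqrt7)/8\approx0.83$, and in \cite{AVP2} for all $\delta$. Our method gives the following.

\begin{theorem}\label{pinched} If $(S^2,g)$ is $\delta$-pinched with $0<\delta<1$, then $L(S^2,g)\leq c(\delta)D(S^2,g)$, where
\[
c(\delta)=1+\frac{2}{\pi\sqrt\delta}\arctan\Big((\sqrt5-1)\tan\frac{\pi\sqrt\delta}{2}\Big).
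\]
\end{theorem}

We have $c(\delta)<1+1/\sqrt\delta<2/\sqrt\delta$ throughout this range. For instance $c(0.83)<2.02$ and $c(1/4)<2.14$, where the earlier constants are about $2.195$ and $4$.

The proof in \cite{AVP} follows an argument of Rotman. It fixes a base point, obtains a topologically non-trivial theta-graph from three minimizing geodesics issuing from that point, and shortens it. The resulting bound $3R$ is attained by the doubled equilateral triangle. Our starting point is to let the base point vary. Suppose that $L>2D$. If the non-trivial theta-graph were essentially unique at every base point, its edges would produce a nowhere vanishing vector field on $S^2$. We deduce that some pair of points is joined by \emph{five} minimizing geodesics, which form five non-trivial theta-graphs. Two of these theta-graphs can be played against each other to prove Theorem~\ref{main}. In non-negative curvature one of the five digons between consecutive geodesics has total curvature at most $4\pi/5$, and this leads to the constant $1+\sec(\pi/5)=\sqrt5$.

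Section~\ref{theta} defines the degree of a theta-graph and constructs the five geodesics. Theorem~\ref{main} is proved in Section~\ref{three}, Theorem~\ref{nonneg} in Section~\ref{pos}, and Theorem~\ref{pinched} in Section~\ref{pinch}. The Appendix contains proofs of two standard length shortening lemmas in the form in which we use them.

\section{Theta-graphs on the 2-sphere}\label{theta}

Throughout, $M=(S^2,g)$ is oriented, $L=L(M)$ and $D=D(M)$. Paths are Lipschitz. We write $|a|$ for the length of a path $a$, $\bar a$ for its reverse, and $ab$ for a concatenation.

A \emph{digon} is a closed embedded disk in $M$ bounded by two geodesic arcs. It is \emph{convex} if both interior angles are less than $\pi$. If $\Omega$ is a convex digon or $\Omega=M$, there is $r>0$ such that any two points of $\Omega$ at distance less than $r$ are joined by a unique minimizing geodesic, which lies in $\Omega$ and depends smoothly on its endpoints.

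\begin{definition}
A \emph{net} is a map of a finite graph to $M$ whose edges are paths, possibly constant. A \emph{deformation} is a homotopy through nets during which the length of each edge varies continuously. A net of total length $\ell$ is \emph{taut} if no deformation through nets of total length at most $\ell$ makes it shorter.
\end{definition}

We allow \emph{constraints}: an edge may be confined to a convex digon, and a vertex may be confined to a minimizing geodesic segment. Deformations are then required to respect the constraints. The following is proved in the Appendix.

\begin{lemma}\label{nets} Fix a graph and a set of constraints.
\begin{enumerate}
\item[(i)] Let $N_k\to N$ be uniformly convergent nets and let $\epsilon>0$. For large $k$ there is a deformation from $N_k$ to $N$, inside the $\epsilon$-neighborhood of the image of $N$, during which no edge exceeds its length in $N_k$ by more than $\epsilon$.
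\item[(ii)] Every net can be deformed to a taut net without exceeding its initial total length.
\item[(iii)] The non-constant edges of a taut net are geodesics, up to parametrization. If the edges at a vertex are non-constant and leave it with unit tangent vectors $u_j$, then $\langle\xi,\sum u_j\rangle\leq0$ for every direction $\xi$ in which that vertex is allowed to move.
\end{enumerate}
\end{lemma}

We also rely on two classical results.

\begin{theorem}[Birkhoff \cite{birk}, see also \cite{croke}]\label{birk}
If a continuous map $S^2\to M$ of non-zero degree sends each parallel to a closed curve of length at most $\lambda$, then $L\leq\lambda$.
\end{theorem}

\begin{theorem}[Grayson \cite{gray}, see also \cite{ang}]\label{gray}
Under the curve shortening flow a smooth embedded closed curve in $M$ stays embedded. It either converges to a point in finite time, or exists for all time and subconverges to a closed geodesic. Two disjoint curves stay disjoint as long as both exist.
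\end{theorem}

Let $c$ be a closed curve with $|c|<L$. A taut closed curve is a point or a closed geodesic, so by Lemma~\ref{nets} we can deform $c$ to a point through curves shorter than $L$. Such a contraction is a map of a disk to $M$. For $x$ not on $c$, let
\[ w_c(x)\in\mathbb Z/2 \]
be the degree of this map over $x$, modulo 2. Two such contractions glue to a map $S^2\to M$, which has degree zero by Theorem~\ref{birk}. Hence $w_c$ does not depend on the contraction. It does not depend on the orientation or parametrization of $c$ either. Moreover, $w_c(x)$ is constant during any deformation of $c$ through curves that are shorter than $L$ and avoid $x$. In particular $w_{a\bar a}=0$ whenever $2|a|<L$.

\begin{definition}
A \emph{theta-graph} is a triple of paths $(a,b,c)$ with the same initial point and the same final point. It is \emph{admissible} if $|a|+|b|$, $|b|+|c|$ and $|c|+|a|$ are all less than $L$. Its \emph{degree} is then
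\[ \deg(a,b,c)=w_{a\bar b}(x)+w_{b\bar c}(x)+w_{c\bar a}(x)\in\mathbb Z/2, \]
where $x$ is any point not on the three paths.
\end{definition}

This is the degree modulo 2 of the map $S^2\to M$ assembled from the three contractions, so it does not depend on $x$. It is symmetric in the three edges and vanishes if two edges coincide. It is locally constant, hence constant, during a deformation through admissible theta-graphs.

\medskip
\emph{For the rest of this section we assume that $L>2D$.}
\medskip

For $p\neq q$ let $G(p,q)$ be the set of minimizing geodesics from $p$ to $q$. Taking initial directions, we regard it as a subset of the unit circle $S_p\subset T_pM$. Distinct $u,v\in G(p,q)$ meet only at $p$ and $q$, so they cut $M$ into two digons. We write $[u,v]$ for the one which contains the directions running counterclockwise from $u$ to $v$ at $p$. The other is $[v,u]$. All digons in this section are of this form.

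Gluing $[u,v]$ to a contraction of $u\bar v$ gives a map $S^2\to M$, so the function $w_{u\bar v}+\mathbf 1_{[u,v]}$ is constant. We call $[u,v]$ \emph{small} if $w_{u\bar v}$ equals $1$ inside it and $0$ outside, and \emph{large} in the opposite case. Exactly one of $[u,v]$ and $[v,u]$ is small. This way of singling out one side of each short separating curve is analogous to the tangles of Robertson and Seymour \cite{RS}.

\begin{lemma}\label{mono}
Two large digons cannot have disjoint interiors. Equivalently, a digon contained in a small digon is small. The digons need not have the same vertices.
\end{lemma}

\begin{proof}
The terms small and large make sense for any disk bounded by a piecewise smooth Jordan curve shorter than $L$, and the type of a disk is preserved when its boundary is deformed by an isotopy through such curves. Given two large digons with disjoint interiors, push their boundaries slightly inward and round the corners. We obtain disjoint large disks with smooth boundaries shorter than $L$.

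Apply the curve shortening flow to both boundaries. Lengths do not increase, so by Theorem~\ref{gray} both curves converge to points in finite time. Until the first of these times they bound disjoint large disks $\Omega_1(t)$ and $\Omega_2(t)$. Just before that time one of the curves, say $\partial\Omega_1(t)$, lies in a ball $U$ so small that the radial contraction of $U$ does not increase lengths. Every closed curve $c\subset U$ with $|c|<L$ has $w_c=0$ outside $U$. Since $\Omega_1(t)$ is large, it therefore contains $M\setminus U$. But then $\Omega_2(t)\subset U$, and $\Omega_2(t)$ is small.
\end{proof}

Three distinct elements of $G(p,q)$ form an admissible theta-graph which cuts $M$ into three digons, its faces. We call them an \emph{essential triple at $p$} if the degree is $1$. By definition the degree equals $1$ plus the number of large faces, modulo 2, and by Lemma~\ref{mono} at most one face is large. Thus \emph{a triple is essential if and only if its three faces are small.}

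The existence part of the next lemma is the coning argument of Rotman presented in \cite[Section 2]{AVP}, which is modeled on \cite{Gro83}.

\begin{lemma}\label{triple}
For each $p\in M$ there is exactly one $q\neq p$ such that $G(p,q)$ contains an essential triple. The essential triples at all points of $M$ form a compact set of triples of unit vectors.
\end{lemma}

\begin{proof}
{\bf Existence}:~Take a smooth triangulation of $M$ whose edges are shorter than $(L-2D)/2$. Join $p$ to each vertex $x$ by a minimizing geodesic $\gamma_x$. An edge $e$ from $x$ to $y$ gives a closed curve $c_e=\gamma_xe\bar\gamma_y$ shorter than $L$. A triangle $T$, together with contractions of the three curves $c_e$ with $e\subset\partial T$, defines a map from the boundary of a tetrahedron to $M$. Its degree modulo 2 is
\[ n_T=\mathbf 1_T(z)+\sum_{e\subset\partial T}w_{c_e}(z), \]
where $z$ is any point not on these three curves. Use the same $z$ for all $T$ and add. Each edge occurs twice, so $\sum_Tn_T=1$, and some triangle has $n_T=1$.

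Now let the edge lengths and the diameters of the triangles tend to zero. Along a subsequence the chosen triangles converge to a point $q$, and the geodesics to their vertices converge to minimizing geodesics $u_0,u_1,u_2$ from $p$ to $q$. Evaluate $n_T$ at a point $z$ not on these limits. By Lemma~\ref{nets}(i) we get $\deg(u_0,u_1,u_2)=1$. In particular the $u_i$ are distinct, and so $q\neq p$.

{\bf Compactness}:~A sequence of essential triples subconverges to a triple of minimizing geodesics with common endpoints. By Lemma~\ref{nets}(i) the limit has degree $1$, so it is again an essential triple.

{\bf Uniqueness}:~Let $\Theta$ and $\Theta'$ be essential triples at $p$, ending at $q\neq q'$. An interior point of a minimizing geodesic from $p$ is joined to $p$ by only one minimizing geodesic. It follows that $\Theta$ and $\Theta'$ meet only at $p$. Hence $\Theta'\setminus\{p\}$ lies in the interior of a face of $\Theta$. Let $\Omega$ be the large digon complementary to that face. Then $\Omega\setminus\{p\}$ is connected and misses $\Theta'$, so $\Omega$ lies in a face of $\Theta'$. This contradicts Lemma~\ref{mono}.
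\end{proof}

The next proposition is the basis for all three theorems. The combinatorial jump from three to five in its proof parallels the role of the winding fractions $1/3$ and $2/5$ in the work of Adamaszek and Adams \cite{AA} on cyclic graphs.

\begin{proposition}\label{five}
If $L>2D$, then there are points $p\neq q$ and distinct geodesics $\gamma_i\in G(p,q)$, $i\in\mathbb Z/5$, in counterclockwise order at $p$, such that every digon $[\gamma_i,\gamma_{i+2}]$ is small. Consequently
\begin{equation}\label{eq:five}
\deg(\gamma_i,\gamma_{i+1},\gamma_{i+3})=1\qquad\text{for all } i\in\mathbb Z/5 .
\end{equation}
\end{proposition}

\begin{proof}
The faces of the triple in (\ref{eq:five}) are $[\gamma_i,\gamma_{i+1}]\subset[\gamma_i,\gamma_{i+2}]$, $[\gamma_{i+1},\gamma_{i+3}]$ and $[\gamma_{i+3},\gamma_{i+5}]$, so the second assertion follows from the first. Suppose that the first is false. For each $p$ put $G_p=G(p,q)$, with $q$ as in Lemma~\ref{triple}.

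{\bf Step 1}:~\emph{$G_p$ splits into three blocks.} Fix an essential triple $u_i\in G_p$, $i\in\mathbb Z/3$, in counterclockwise order. Let $B_i$ be the set of $v\in G_p$ for which $(u_{i-1},v,u_{i+1})$ is essential. It is compact and contains $u_i$. Since $[u_{i-1},u_{i+1}]$ is large, $v$ belongs to $B_i$ exactly when it lies in the open counterclockwise arc from $u_{i-1}$ to $u_{i+1}$ and both $[u_{i-1},v]$ and $[v,u_{i+1}]$ are small.

Consider $v\in G_p$ in the open arc from $u_i$ to $u_{i+1}$. Then $v\notin B_{i+2}$, and $[u_i,v]$ and $[v,u_{i+1}]$ are small by Lemma~\ref{mono}. So $v\in B_i$ if and only if $[u_{i+2},v]$ is small, and $v\in B_{i+1}$ if and only if $[u_{i+2},v]$ is large. By Lemma~\ref{mono} again, along this arc the elements of $B_i$ precede those of $B_{i+1}$. Hence $G_p$ is the disjoint union of the $B_i$, and $B_i=G_p\cap J_i$ for pairwise disjoint closed arcs $J_i\subset S_p$ with endpoints in $B_i$. An arc $J_i$ may be a single point.

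{\bf Step 2}:~\emph{A triple at $p$ is essential if and only if it has one member in each block.} Let $v\in B_i$ and $v'\in B_{i+1}$, and suppose that $[v,v']$ is large. Then it is contained in neither of the small digons $[v,u_{i+1}]$ and $[u_i,v']$. Therefore
\[ v,\quad u_i,\quad u_{i+1},\quad v',\quad u_{i+2} \]
are distinct and in counterclockwise order. The five digons
\[ [v,u_{i+1}],\quad [u_i,v'],\quad [u_{i+1},u_{i+2}],\quad [v',v],\quad [u_{i+2},u_i] \]
are all small, which we assumed does not happen. So $[v,v']$ is small for all $v\in B_i$ and $v'\in B_{i+1}$, and a triple with one member in each block is essential. Conversely, suppose that a triple lies in $B_i\cup B_{i+1}$. Let $v$ be the first point of $J_i$ and $v'$ the last point of $J_{i+1}$. One face of the triple contains the large digon $[v',v]$, so the triple is not essential.

It follows that the partition of $G_p$ into blocks does not depend on the triple chosen in Step 1. Neither do the three open arcs which make up $S_p\setminus(J_0\cup J_1\cup J_2)$. We call these arcs the \emph{gaps} at $p$.

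{\bf Step 3}:~\emph{Gaps persist.} Fix $p_0$, and identify the circles $S_p$ for $p$ near $p_0$ by means of an orthonormal frame. Let $I_0,I_1,I_2$ be non-empty compact arcs, one in each gap at $p_0$. We claim that they lie in three different gaps at every $p$ close enough to $p_0$. By the compactness in Lemma~\ref{triple}, every essential triple at such a $p$ is close to an essential triple at $p_0$. It therefore has one member in each component of $S_p\setminus(I_0\cup I_1\cup I_2)$. By Step 2 we may fix two members of an essential triple at $p$ and let the third run through its block. Hence each component contains exactly one whole block at $p$, which proves the claim.

{\bf Step 4}:~\emph{A vector field.} By Step 3, $M$ has a finite open cover by sets $U_k$, each carrying three continuous unit vector fields which at every point lie one in each gap. Let $\rho_k$ be a subordinate partition of unity. In each gap at $p$, average the vectors supplied by the sets $U_k\ni p$ with weights $\rho_k(p)$, using the angle along the gap as an affine coordinate. This selects one vector in each gap at each point.

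Near any $p_0$ the selected vectors form three continuous vector fields. To see this, apply Step 3 to arcs $I_0,I_1,I_2$ whose interiors contain all the vectors supplied at $p_0$: at nearby points the averages are computed inside these fixed arcs. The selected vectors thus form a three-sheeted covering of $M$ inside the unit tangent bundle. Since $M$ is simply connected, this covering has a section. The section is a continuous unit vector field on the 2-sphere, a contradiction.
\end{proof}

\section{Proof that $L(S^2,g)\leq 3D(S^2,g)$}\label{three}

We need two lemmas. The first restates in our language the figure eight argument behind the bound $4D$; see \cite{calabi, NR, Sab} and Rotman's weighted length shortening in \cite[Section 2]{AVP}. Applied to any essential triple it gives that bound.

\begin{lemma}\label{eight}
If a theta-graph $(a,m,e)$ satisfies $|a|+2|m|+|e|<L$, then its degree is $0$.
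\end{lemma}

\begin{proof}
Slide the final vertex backward along $m$, shortening $m$ and prolonging $a$ and $e$. This is a deformation through admissible theta-graphs. At its end the middle edge is constant, and the other two edges are loops at one point with total length less than $L$. Deform this pair of loops to a taut net by Lemma~\ref{nets}(ii), keeping the middle edge constant at the moving vertex. The degree is unchanged. If one of the resulting loops is constant, then two edges coincide and the degree is $0$.

Otherwise we have two geodesic loops whose four outgoing unit tangent vectors sum to zero. Four unit vectors in a plane with zero sum form two pairs of opposite vectors. So either each loop is a closed geodesic, or the two loops, suitably oriented, concatenate to a closed geodesic. Both are impossible, since the total length is less than $L$.
\end{proof}

The second lemma shrinks the boundary of a convex digon while keeping two marked points on a chord.

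\begin{lemma}\label{slide}
Let $\gamma_0,\gamma_1,\gamma_2$ be distinct minimizing geodesics from $p$ to $q$ of length $d<L/2$, in counterclockwise order, with $[\gamma_0,\gamma_2]$ convex. Parametrize $\gamma_1$ by arc-length. There is a deformation $(a_t,b_t)$, $0\leq t\leq1$, of the pair $(\gamma_0,\gamma_2)$ such that $a_t$ and $b_t$ both run from $\gamma_1(s_t)$ to $\gamma_1(s'_t)$, and
\[ 0\leq s_t\leq s'_t\leq d,\qquad s_1=s'_1,\qquad |a_t|+|b_t|\leq 2d. \]
\end{lemma}

\begin{proof}
Regard $(\gamma_0,\gamma_2)$ as a net with two vertices and two edges. Confine the vertices to $\gamma_1$, the first edge to $[\gamma_0,\gamma_1]$, and the second edge to $[\gamma_1,\gamma_2]$. Both digons are convex. Apply Lemma~\ref{nets}(ii). If the vertices meet during the deformation, we stop when they first do so and are done.

Otherwise we reach a taut pair of geodesics $a,b$ from $\gamma_1(s)$ to $\gamma_1(s')$, with $s<s'$. Let $\theta_a,\theta_b\in[0,\pi]$ be the angles that their initial directions make with $\dot\gamma_1(s)$. The first vertex may move forward, so Lemma~\ref{nets}(iii) gives $\cos\theta_a+\cos\theta_b\leq0$, that is, $\theta_a+\theta_b\geq\pi$. The angle of $[\gamma_0,\gamma_2]$ at $p$ is less than $\pi$, so $s>0$. The vertex may then also move backward, and hence $\theta_a+\theta_b=\pi$. The two initial directions lie in opposite closed half-planes bounded by the tangent line of $\gamma_1$, so they are opposite vectors. The same argument applies at $\gamma_1(s')$. Thus $a\bar b$ is a non-constant closed geodesic of length at most $2d<L$, a contradiction.
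\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $L>3D$. Let $\gamma_0,\dots,\gamma_4$ be the geodesics of Proposition~\ref{five}, and let $d\leq D$ be their common length.

We first show that one of the digons $[\gamma_i,\gamma_{i+2}]$ is convex. The angles of $[\gamma_i,\gamma_{i+2}]$ and $[\gamma_{i+2},\gamma_{i+4}]$ at $p$ add up to less than $2\pi$. Among any three residues modulo 5, two differ by 2. Hence at most two of the five digons have angle at least $\pi$ at $p$. Likewise at most two have angle at least $\pi$ at $q$. So one of them is convex, and after a cyclic relabeling it is $[\gamma_0,\gamma_2]$.

Take $a_t,b_t,s_t,s'_t$ from Lemma~\ref{slide}, and let $m_t=\gamma_1|_{[s_t,s'_t]}$. Let $e_t$ be the path which runs from $\gamma_1(s_t)$ backward along $\gamma_1$ to $p$, then along $\gamma_3$ to $q$, and then backward along $\gamma_1$ to $\gamma_1(s'_t)$. Define $f_t$ in the same way with $\gamma_4$ in place of $\gamma_3$. Then
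\[ |a_t|+|b_t|\leq2d,\qquad |m_t|+|e_t|=|m_t|+|f_t|=2d. \]
We have two families of theta-graphs, $(a_t,m_t,e_t)$ and $(b_t,m_t,f_t)$. They start at $(\gamma_0,\gamma_1,\gamma_3)$ and $(\gamma_2,\gamma_1,\gamma_4)$, both of which have degree $1$ by (\ref{eq:five}).

The continuous function $\min\{|a_t|,|b_t|\}+|m_t|$ equals $2d$ at $t=0$ and is at most $d$ at $t=1$. Let $\tau$ be the first time at which it equals $d$. The two families play symmetric roles, so we may assume that $|a_\tau|+|m_\tau|=d$. For $t\leq\tau$ we have $|b_t|+|m_t|\geq d$, and therefore
\[ |a_t|+|e_t|\leq(2d-|b_t|)+(2d-|m_t|)\leq3d. \]
Also $|a_t|+|m_t|\leq3d$ and $|m_t|+|e_t|=2d$. Since $3d<L$, the theta-graph $(a_t,m_t,e_t)$ is admissible for all $t\leq\tau$, and so $\deg(a_\tau,m_\tau,e_\tau)=1$. On the other hand
\[ |a_\tau|+2|m_\tau|+|e_\tau|=d+2d<L, \]
so this degree is $0$ by Lemma~\ref{eight}. This contradiction proves the theorem.
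\end{proof}

\section{Non-negative metrics on the 2-sphere}\label{pos}

Under a lower curvature bound we can move one of the five geodesics onto its neighbor through fairly short paths. To treat Theorems~\ref{nonneg} and~\ref{pinched} together, we assume in this section that
\begin{equation}\label{eq:curv}
\text{either}\quad K\geq\kappa=0\qquad\text{or}\quad K>\kappa>0,
\end{equation}
where $\kappa$ is a constant. In the second case $D<\pi/\sqrt\kappa$ by Myers' theorem. For $0<d\leq D$ put
\[
\Phi_0(d)=d\sec\frac\pi5,\qquad
\Phi_\kappa(d)=\frac2{\sqrt\kappa}\arctan\Big(\sec\frac\pi5\,\tan\frac{\sqrt\kappa\,d}2\Big)\quad(\kappa>0).
\]
These functions are increasing and satisfy $\Phi_\kappa(d)\geq d$.

We use the following observation several times. If a geodesic in a convex digon $\Omega$ touches $\partial\Omega$ other than at its own ends, then it is a subarc of a side. Indeed, it cannot pass through a vertex, and at any other boundary point it must be tangent to the side.

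The first lemma is the usual mountain pass principle, and is proved in the Appendix.

\begin{lemma}\label{pass}
Let $\Omega$ be a convex digon with vertices $p,q$, and suppose that every geodesic in $\Omega$ from $p$ to $q$ has length at most $\lambda$. For every $\epsilon>0$, one side of $\Omega$ can be deformed to the other through paths from $p$ to $q$ of length at most $\lambda+\epsilon$.
\end{lemma}

The next estimate is of a classical type; compare Aleksandrov and Strel'tsov \cite{AS}. We prove it by Aleksandrov's method of developing a curve about a point.

\begin{lemma}\label{develop}
Assume (\ref{eq:curv}). Let $\Omega$ be a digon whose angles satisfy $\alpha+\beta\leq2\pi/5$, and whose sides are a minimizing geodesic $\gamma$ of length $d$ and a geodesic $\eta$. Then $|\eta|\leq\Phi_\kappa(d)$.
\end{lemma}

\begin{proof}
Give $\Omega$ its intrinsic metric. Since $\Omega$ is convex, this metric agrees locally with that of $M$, and its shortest paths are geodesics of $M$. By Toponogov's globalization theorem \cite[Section 10.3]{BBI}, the angles of a triangle of shortest paths in $\Omega$ are at least those of the comparison triangle in the plane or sphere $M_\kappa$ of constant curvature $\kappa$. When $\kappa>0$, the strict inequality in (\ref{eq:curv}) ensures that all such triangles have perimeter less than $2\pi/\sqrt\kappa$ \cite[Section 10.4]{BBI}.

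Let $\eta\colon[0,\ell]\to\Omega$ have unit speed and run from the vertex $p$ with angle $\alpha$ to the vertex $q$ with angle $\beta$. Let $t_1>0$ be the largest time for which $\eta|_{[0,t_1]}$ is a shortest path in $\Omega$. If $t_1=\ell$, then $\ell=d$ and we are done. Otherwise choose $t_1<\dots<t_n=\ell$ so that each $\eta|_{[t_j,t_{j+1}]}$ is minimizing. Put $x_j=\eta(t_j)$, and let $\sigma_j$ be a shortest path in $\Omega$ from $p$ to $x_j$, with $\sigma_1=\eta|_{[0,t_1]}$ and $\sigma_n=\gamma$.

For $1<j<n$ the path $\sigma_j$ is not a subarc of a side. So it meets $\partial\Omega$ only at its ends, and it is transverse to $\eta$ at $x_j$. No $\sigma_j$ contains another, so these shortest paths meet only at $p$. They therefore leave $p$ in the order of their indices, and the angles between consecutive ones add up to $\alpha$.

The comparison triangles of the triangles $px_jx_{j+1}$ are non-degenerate, since none of their angles equals $\pi$. At $x_1$ this follows from the choice of $t_1$, and at every other vertex it follows from the angle comparison. Lay these triangles side by side around a point $\tilde p\in M_\kappa$. They form an embedded polygon $P=\tilde p\,\tilde x_1\cdots\tilde x_n$. By the angle comparison, the angle of $P$ is at most $\alpha$ at $\tilde p$, at most $\beta$ at $\tilde x_n$, and at most $\pi$ at the other vertices. So $P$ is convex. The side $\tilde p\,\tilde x_n$ has length $d$, and the remaining sides have total length $\ell$.

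It follows that $P$ lies in the triangle of $M_\kappa$ with base $\tilde p\,\tilde x_n$ and base angles $\alpha,\beta$. Perimeter is monotone under inclusion of convex sets, so $\ell$ is at most the sum $S$ of the other two sides of this triangle. Mollweide's formula for $\kappa=0$ and Napier's analogy for $\kappa>0$ give, respectively,
\[
S=\frac{\cos\frac{\alpha-\beta}2}{\cos\frac{\alpha+\beta}2}\;d,
\qquad\qquad
\tan\frac{\sqrt\kappa\,S}2=\frac{\cos\frac{\alpha-\beta}2}{\cos\frac{\alpha+\beta}2}\;\tan\frac{\sqrt\kappa\,d}2 .
\]
The quotient of cosines is positive and at most $\sec(\pi/5)$. In the spherical case $\sqrt\kappa\,S/2$ lies in $(0,\pi)$ and has positive tangent, so it lies in $(0,\pi/2)$. In both cases $S\leq\Phi_\kappa(d)$.
\end{proof}

\begin{proposition}\label{kappa}
If (\ref{eq:curv}) holds, then $L\leq D+\Phi_\kappa(D)$.
\end{proposition}

\begin{proof}
Suppose that $L>D+\Phi_\kappa(D)$. Then $L>2D$, and Proposition~\ref{five} provides geodesics $\gamma_0,\dots,\gamma_4$ from $p$ to $q$ of length $d\leq D$. The ten angles of the digons $[\gamma_i,\gamma_{i+1}]$ add up to $4\pi$. After a cyclic relabeling, the two angles of $\Omega=[\gamma_0,\gamma_1]$ add up to at most $4\pi/5$. Thus $\Omega$ is convex, and $\int_\Omega K\leq4\pi/5$ by Gauss-Bonnet.

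We claim that every geodesic $\eta$ in $\Omega$ from $p$ to $q$ has length at most $\Phi_\kappa(d)$. This is clear for the two sides. Any other $\eta$ meets $\partial\Omega$ only at its ends. If it had a self-intersection, it would contain a simple geodesic loop. By Gauss-Bonnet, the disk in $\Omega$ bounded by that loop would have total curvature at least $\pi$. This is impossible, since $K\geq0$ and $\int_\Omega K<\pi$. So $\eta$ is simple and cuts $\Omega$ into two digons. One of them has angle sum at most $2\pi/5$, and its second side is $\gamma_0$ or $\gamma_1$. The claim now follows from Lemma~\ref{develop}.

Choose $\epsilon>0$ with $d+\Phi_\kappa(d)+\epsilon<L$. By Lemma~\ref{pass} there is a deformation $a_t$ from $\gamma_0$ to $\gamma_1$, with fixed endpoints, such that $|a_t|\leq\Phi_\kappa(d)+\epsilon$. The theta-graphs $(a_t,\gamma_1,\gamma_3)$ are all admissible. The first has degree $1$ by (\ref{eq:five}). The last has degree $0$, since two of its edges coincide. This is a contradiction.
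\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonneg}]
Take $\kappa=0$ in Proposition~\ref{kappa} and use $\sec(\pi/5)=\sqrt5-1$.
\end{proof}

\section{Metrics of pinched curvature on the 2-sphere}\label{pinch}

Define $F(x)=\arctan\big((\sqrt5-1)\tan x\big)$ for $0\leq x<\pi/2$, and extend it continuously by $F(\pi/2)=\pi/2$. Theorem~\ref{pinched} is a consequence of the following estimate, which needs no upper bound on the curvature and is an equality for the unit sphere.

\begin{theorem}\label{lower}
If $(S^2,g)$ has $K\geq1$, then $L\leq D+2F(D/2)$.
\end{theorem}

\begin{proof}
Myers' theorem gives $D\leq\pi$. Apply Proposition~\ref{kappa} with $0<\kappa<1$ and let $\kappa\to1$.
\end{proof}

As in \cite{AVP, AVP2}, the upper curvature bound enters only through Klingenberg's theorem \cite{kling}: a 2-sphere with $0<K\leq K_{\max}$ has injectivity radius at least $\pi/\sqrt{K_{\max}}$.

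\begin{proof}[Proof of Theorem~\ref{pinched}]
Rescale so that $1\leq K\leq1/\delta$. Then $\pi\sqrt\delta\leq D\leq\pi$. With $\mu=\sqrt5-1>1$, the derivative
\[ F'(x)=\frac{\mu}{\cos^2x+\mu^2\sin^2x} \]
is decreasing on $[0,\pi/2]$. Since $F(0)=0$, the quotient $F(x)/x$ is decreasing as well. Theorem~\ref{lower} now gives
\[
\frac LD\leq1+\frac{F(D/2)}{D/2}\leq1+\frac{F(\pi\sqrt\delta/2)}{\pi\sqrt\delta/2}=c(\delta). \qedhere
\]
\end{proof}

\section{Appendix}

Both proofs below are variants of Birkhoff's curve shortening; see \cite{croke} for its use in convex domains. We choose $r>0$ as at the beginning of Section~\ref{theta}, small enough for $M$ and for all the digons involved.

\begin{proof}[Proof of Lemma~\ref{nets}]
An arc $c|_{[t_0,t_1]}$ of diameter less than $r$ can be \emph{straightened}: replace $c|_{[t_0,t]}$ by the minimizing geodesic with the same endpoints, and let $t$ run from $t_0$ to $t_1$. This is a deformation which respects the constraints and does not increase length.

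(i) Subdivide the edges of the graph so that $N$ maps each piece to a set of diameter less than $\min\{r,\epsilon\}/10$. For large $k$ the same is true of $N_k$. Straighten all pieces of $N_k$. Next move the subdivision points, including the vertices, along minimizing geodesics to their positions in $N$, keeping consecutive points joined by minimizing geodesics. Finally run the straightening of $N$ backward. All three stages respect the constraints and stay within $\epsilon$ of the image of $N$. The first does not increase lengths. The second changes them by an amount which tends to zero as $k\to\infty$, since the subdivision is fixed. In the third each edge is no longer than it is in $N$. By lower semicontinuity of length, for large $k$ this is at most its length in $N_k$ plus $\epsilon$.

(ii) Let $\ell_0$ be the initial total length, and let $\mathcal N$ be the set of nets which can be reached by deformations through nets of total length at most $\ell_0$. Let $\ell$ be the infimum of total length on $\mathcal N$. A member of $\mathcal N$ of total length $\ell$ is taut, so we are done if $\ell=\ell_0$. If $\ell<\ell_0$, take a minimizing sequence in $\mathcal N$. We may assume that its edges have constant speed, since interpolating linearly between two monotone parametrizations is a deformation which preserves length. By Arzel\`a-Ascoli a subsequence converges uniformly to a net of total length at most $\ell$. By (i) this net belongs to $\mathcal N$.

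(iii) If a non-constant edge is not a reparametrized geodesic, then straightening a suitable subarc shortens the net. Now move a vertex with initial velocity $\xi$, and replace a short initial piece of each incident edge by the minimizing geodesic from the new position. This deformation respects the constraints. By the first variation formula, the derivative of total length is $-\langle\xi,\sum u_j\rangle$. For a taut net this cannot be negative.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{pass}]
Parametrize both sides with constant speed on $[0,1]$. Since $\Omega$ is a disk, they are joined by a homotopy $c_t$ in $\Omega$ with fixed endpoints. After replacing the $c_t$ by inscribed geodesic polygons with a common fine subdivision, we may assume that they are all $C$-Lipschitz for some $C$. Choose $n>4C^2/r^2$. Let $X$ be the compact set of sequences $x=(x_0,\dots,x_n)$ in $\Omega$ with $x_0=p$, $x_n=q$ and
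\[ E(x)=n\sum_{j=1}^n\dist(x_{j-1},x_j)^2\leq C^2. \]
Consecutive points of such a sequence are less than $r/2$ apart. So $x$ determines a geodesic polygon in $\Omega$, which depends continuously on $x$ and has length at most $\sqrt{E(x)}$. The sequences $(c_t(j/n))_j$ form a path in $X$.

Define $\Psi\colon X\to X$ by replacing $x_1,\dots,x_{n-1}$, one after another, by the midpoint of their two neighbors. This map is continuous, and $E(\Psi(x))\leq E(x)$. Equality holds only if $x$ consists of equally spaced points on a geodesic, in which case $E(x)\leq\lambda^2$. By compactness, $\Psi$ lowers $E$ by a definite amount on the set $\{E\geq(\lambda+\epsilon)^2\}$. So some iterate of $\Psi$ carries our path into $\{E<(\lambda+\epsilon)^2\}$. Since $\Psi$ fixes the two ends of the path, the corresponding polygons give the required deformation.
\end{proof}

\end{document}
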